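\documentclass[reqno,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H^{N-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\I}{\mathcal I}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathsf e}
\newcommand{\one}{\mathds 1}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\sm}{\setminus}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\dist}{dist}
\let\O=\Omega

\begin{document}

\title[From brittle damage to crack growth on a fixed mesh]{Quasi-static crack growth as a limit of brittle damage on a fixed mesh}
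\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simplest finite element version of Francfort and Marigo's brittle damage evolution in linearized elasticity. The displacement is continuous and piecewise affine, each element is either sound or deleted for good, and deleting an element costs its volume divided by the mesh size. The computations of Allaire-Jouve-Van Goethem suggest that schemes of this kind approximate the growth of brittle cracks. Standard fixed meshes, however, make the toughness depend on the direction of the crack, and convergence to the isotropic model has been proved only in dimension two, with a mesh that is optimized again at each time step. In every dimension $N\ge2$ we construct one shape regular triangulation, independent of all the data, such that on its dilations the scheme converges to a quasi-static crack evolution with the exact isotropic toughness. At every time the strains converge strongly and the rescaled damaged volumes converge to the surface measure of the crack. The starting point is Bonhomme's observation that the surface energy comes from the least thickness that the mesh allows for a damaged layer.
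\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The damage and fracture models of Francfort and Marigo}
Consider a linearly elastic body $\O\subset\R^N$ with a symmetric positive definite Hooke tensor $\mathbf A$. In the brittle damage model of \cite{FM1}, the stiffness drops to a lower value $\eta\mathbf A_0$ on a set $D$, at a cost proportional to the volume of $D$. The total energy of a displacement $u$ is
\begin{equation}\label{eq:damage}
\frac12\int_{\O\sm D}\mathbf Ae(u):e(u)\,dx+\frac\eta2\int_D\mathbf A_0e(u):e(u)\,dx+\frac\kappa\e|D| .
\end{equation}
In the brittle fracture model of \cite{FM2}, the displacement may jump across a crack $K$, and the total energy is
\begin{equation}\label{eq:griffith}
\frac12\int_\O\mathbf Ae(u):e(u)\,dx+\kappa\HH(K).
\end{equation}
In both models a quasi-static evolution is obtained by successive minimizations, under the constraint that $D$, or $K$, grows in time. Time-continuous crack evolutions were constructed in \cite{FL} for antiplane shear and in \cite{FS} for planar linearized elasticity.

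\subsection{Motivation and results}
Allaire-Jouve-Van Goethem \cite{AJVG} simulated crack growth on a fixed mesh by means of \eqref{eq:damage} with $\eta$ and $\e$ small, and conjectured that this approximates the fracture model. Without a mesh, \eqref{eq:damage} never converges to \eqref{eq:griffith}, as shown by Babadjian-Iurlano-Rindler \cite{BIR}. Bonhomme \cite{B} reconciled the two facts in the static planar case. A mesh of size $h$ forbids damaged layers much thinner than $h$. When $\eta\ll\e\sim h$, the thinnest admissible layer has a finite cost per unit length, and this cost is the toughness of the limit.

In \cite{B}, as in the works of Chambolle-Dal Maso \cite{CDM} and Babadjian-Bonhomme \cite{BB}, the mesh is an unknown of the problem and is rebuilt around the crack. This is how isotropy is obtained: on the usual structured meshes the limit toughness depends on the normal to the crack \cite{N1,N2}. The only convergence result for the corresponding evolution that we know of is due to Crismale-Friedrich-Seutter \cite{CFS}. It holds for $N=2$ and $\eta=0$, with a new mesh at each time step. Other approximations of crack growth use a second length scale, through a phase field \cite{G} or a nonlocal cost \cite{DF}, or discontinuous elements with movable vertices \cite{GP}; these three results concern antiplane shear. Fixed discretizations without preferred directions have also been considered, namely random lattices for the static Mumford-Shah functional \cite{R} and planar pinwheel meshes for cohesive elements \cite{RS,PVG}.

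Two questions were thus left open. Can the local, irreversible damage scheme converge to the isotropic fracture evolution on a mesh which is fixed in advance, even for $N=2$? Does some finite element scheme converge to this evolution in three-dimensional linearized elasticity? We answer both in the affirmative, for $\eta=0$ and $\e=h$.

\medskip
Let $N\ge2$ and let $\O\subset\R^N$ be a bounded Lipschitz open set whose boundary is of class $C^1$ near $\HH$-almost every point. Let $\Sigma\subset\partial\O$, the traction-free part, be a closed and possibly empty set whose relative boundary is $\HH$-negligible. On $\partial\O\sm\Sigma$ we impose a displacement $w\in C^2([0,1]\times\R^N;\R^N)$, and we write all displacements in the form $w(t)+u$. We fix $\kappa>0$ and an open ball $B\supset\overline\O$.

\begin{defn}\label{def:scheme}
A \emph{mesh} is a face-to-face tiling $\mathbf T$ of $\R^N$ by closed simplices of diameter at most $C$, each containing a ball of radius $1/C$, for some $C>0$. For small $h>0$ we set $\mathbf T_h=h\mathbf T$. We denote by $X_h$ the set of pairs $(U,D)$ such that $U:\R^N\to\R^N$ is continuous, affine on each simplex of $\mathbf T_h$ and zero at the vertices outside $\O$, and $D\subset B$ is a union of simplices of $\mathbf T_h$. Let $\O_h$ be the union of the simplices with a vertex in $\O$, let $\Sigma_h$ be the union of those meeting $\Sigma$, and let $w_h(t)$ be the Lagrange interpolation of $w(t)$. We set
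$$
\W_h(t,U,D)=\frac12\int_{\O_h\sm D}\mathbf Ae(w_h(t)+U):e(w_h(t)+U)\,dx,\qquad
\E_h(t,U,D)=\W_h(t,U,D)+\frac\kappa h|D\sm\Sigma_h| .
$$
Given times $0=t_0^h<t_1^h<\dots<t^h_{n_h}=1$, a \emph{discrete evolution} is obtained by setting $D^{-1}=\Sigma_h$ and choosing successively
\begin{equation}\label{eq:scheme}
(U^i,D^i)\in\operatorname{argmin}\big\{\E_h(t_i^h,U,D):\ (U,D)\in X_h,\ D\supset D^{i-1}\big\}.
\end{equation}
If $t_i^h$ is the largest of these times not exceeding $t$, we write $t^h=t^h_i$ and $(U_h(t),D_h(t))=(U^i,D^i)$.
\end{defn}

Minimizers exist, because there are finitely many sets $D$ and each $\W_h(t,\cdot,D)$ is a nonnegative quadratic polynomial on a finite dimensional space. For the limit problem, let $X$ be the set of all $u\in GSBD^2(B)$ vanishing a.e.\ outside $\O$, extended by zero, and let
$$
\W(t,u)=\frac12\int_\O\mathbf Ae(w(t)+u):e(w(t)+u)\,dx .
$$

\begin{defn}\label{def:evolution}
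A \emph{quasi-static crack evolution} is a family of functions $u(t)\in X$ and rectifiable sets $K(t)\subset\overline\O\sm\Sigma$, $t\in[0,1]$, with $J_{u(t)}\subset K(t)\cup\Sigma$, such that $\E(t):=\W(t,u(t))+\kappa\HH(K(t))$ and the following conditions hold.
\begin{itemize}
\item[-] \emph{Initial minimality:} $\E(0)\le\W(0,v)+\kappa\HH(J_v\sm\Sigma)$ for all $v\in X$.
\item[-] \emph{Irreversibility:} $K(s)\subset K(t)$ for $s\le t$.
\item[-] \emph{Stability:} $\W(t,u(t))\le\W(t,v)+\kappa\HH\big(J_v\sm(K(t)\cup\Sigma)\big)$ for all $t$ and all $v\in X$.
\item[-] \emph{Energy balance:} $\E(t)=\E(0)+\int_0^t\int_\O\mathbf Ae(w(r)+u(r)):e(\dot w(r))\,dx\,dr$ for all $t$.
\end{itemize}
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
For every $N\ge2$ there is a mesh $\mathbf T$, depending only on $N$, with the following property. Let $\O,\Sigma,\mathbf A,\kappa,w$ be as above, and let $(U_h,D_h)$ be any sequence of discrete evolutions such that $h\to0$ and $\max_i(t^h_i-t^h_{i-1})\to0$. Then there are a subsequence and a quasi-static crack evolution $(u,K)$ such that, for every $t\in[0,1]$,
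\begin{align*}
e\big(w_h(t^h)+U_h(t)\big)\one_{\O_h\sm D_h(t)}&\to e\big(w(t)+u(t)\big)\one_\O&&\text{strongly in }L^2(\R^N),\\
h^{-1}\one_{D_h(t)\sm\Sigma_h}\,dx&\wto\HH\res K(t)&&\text{weakly* as measures.}
\end{align*}
In particular, the elastic and the dissipated energies converge separately at every time.
\end{thm}

The static counterpart is proved along the way.

\begin{thm}\label{thm:static}
On the same mesh, let $\mathcal F_h(U)=\inf\{\E_h(0,U,D):(U,D)\in X_h,\ D\supset\Sigma_h\}$, with $\inf\emptyset=+\infty$. As $h\to0$, the functionals $\mathcal F_h$ $\Gamma$-converge, for the convergence in measure on $B$, to the functional equal to $\W(0,u)+\kappa\HH(J_u\sm\Sigma)$ on $X$ and to $+\infty$ elsewhere.
\end{thm}

\begin{rem}
\begin{itemize}
\item[-] No relation between $h$ and the time step is needed. The existence of a crack evolution is not assumed, but follows from the proof.
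\item[-] The function $u(t)$ is a limit of $U_h(t)$ up to rigid motions on the pieces that have broken off, in the sense of Definition \ref{def:conv}, along a subsequence which may depend on $t$.
\item[-] By \cite{N1,N2}, the theorems cannot hold on every mesh. We do not treat a positive residual stiffness or local minimizers, and we give no rate of convergence.
\end{itemize}
\end{rem}

\subsection{Strategy of proof}
We take from \cite{B} the principle that the toughness is set by the thinnest available layer, and that the thickness of this layer is a parameter which one may tune. Instead of building the layer once the crack is known, we lay in advance layers of thickness $h$ along a sparse family of hyperplanes, which become dense in position and direction as $h\to0$. All the other elements have size $h/\tau$, where $\tau=\tau(N)$ is small but fixed. Flat cracks of any direction can then be approximated at cost $\kappa$ per unit area. Flat solid elements inserted between ordinary ones are familiar in engineering \cite{MMBR}. To fill the space between the layers we use the Delaunay argument of Ambrosio-Brena-Conti \cite{ABC}.

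The lower bound has to exclude cheaper mechanisms. The energy does not see rotations, so that sound elements touching along an edge or at a vertex act as a hinge, and a layer need not be entirely deleted in order to open. However, a nonzero rigid motion vanishes at most on a set of codimension two. We turn this into a counting argument which shows that hinges are rare (Lemma \ref{lem:reduction}).

For the evolution, the main issue is the stability of the limit. In the jump transfer method of Francfort-Larsen \cite{FL}, one finds a surface which separates the two sides of the crack and lies mostly in the approximating crack. Their tool, the coarea formula, is not available for symmetric gradients. Moreover, a hinged damaged zone may allow one jump and resist another one, in which case no such surface exists. We proceed in two stages. First, separation does hold wherever the damage costs hardly more than a flat crack (Proposition \ref{prop:separation}). This rests on a Lipschitz approximation in the spirit of the regularity theory for minimal surfaces and for the Mumford-Shah functional \cite[Chapter 8]{AFP}. Second, the discrete energy inequality forces almost every point of the crack to be created at exactly the cost of a flat crack. This is proved before stability is known, by modifying the discrete solution only near the new part of the crack.

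\subsection{Organization of the paper}
Section \ref{sec:notation} fixes the notation and recalls three results on $GSBD$. The mesh is constructed in Section \ref{sec:mesh}. Section \ref{sec:lower} contains the compactness result and the lower bound. In Section \ref{sec:upper} we describe the local modifications and prove Theorem \ref{thm:static}. Section \ref{sec:separation} deals with separation, and Theorem \ref{thm:main} is proved in Section \ref{sec:evolution}.

\section{Notation and preliminaries}\label{sec:notation}

\subsection{Notation}
Dividing the energies by $\kappa$, we assume from now on that $\kappa=1$.

\medskip\noindent\textbf{Measures.} We write $|E|$ for the Lebesgue measure in $\R^N$ or $\R^{N-1}$. \emph{Rectifiable} sets are Borel, countably $(N-1)$-rectifiable and of finite $\HH$ measure. Inclusions between them, and the words ``almost every point'' of such a set, refer to $\HH$. If $m$ is a finite measure and $S$ is rectifiable with normal $\nu$, the \emph{density} $\theta$ of $m$ on $S$ is its derivative with respect to $\HH\res S$. At almost every $x\in S$,
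\begin{equation}\label{eq:blowup}
r^{1-N}m(x+r\,\cdot)\wto\theta(x)\,\HH\res\nu(x)^\perp\quad\text{locally weakly* as }r\to0 ,
\end{equation}
see \cite[Chapter 2]{AFP}. For $x\in S\subset\overline\O$ we denote by $Q_r(x)$ an open cube of center $x$ and side $r$ with two faces orthogonal to $\nu(x)$, whose orientation depends only on $\pm\nu(x)$, and we write $y_N=(y-x)\cdot\nu(x)$. On $S\cap\partial\O$ we take $\nu$ to be the outer normal to $\O$. For a set $O$, we denote by $O'$ its neighborhood of width $Ch$, where $C$ is independent of $h$ and $O$ and may change from line to line.

\medskip\noindent\textbf{Affine functions.} A \emph{rigid motion} is an affine map with skew-symmetric gradient. If $p$ is affine, $Q$ is a convex body and $E\subset Q$ satisfies $|E|\ge c|Q|$, then
\begin{equation}\label{eq:remez}
\sup_Q|p|^2\le\frac{C(N,c)}{|E|}\int_E|p|^2\,dx .
\end{equation}
Hence affine functions which converge in measure on a set of positive measure converge locally uniformly.

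\medskip\noindent\textbf{Functional spaces.} We refer to \cite{AFP} for sets of finite perimeter and Caccioppoli partitions, and to \cite{DM} for the space $GSBD^2$. A function is \emph{piecewise Lipschitz} if it is Lipschitz on each cell of a locally finite polyhedral partition.

\medskip\noindent\textbf{Elastic energy.} We write $\langle f,f'\rangle=\int_{\R^N}\mathbf Af:f'\,dx$, $\|f\|^2=\langle f,f\rangle$ and $g(t)=e(w(t))\one_\O$. If $|D_h|\to0$, then $e(w_h(t))\one_{\O_h\sm D_h}\to g(t)$ in $L^2$, uniformly in $t$. If moreover $e(U_h)\one_{\R^N\sm D_h}$ is bounded in $L^2$, it follows that, uniformly in $t$,
\begin{equation}\label{eq:Wh}
\W_h(t,U_h,D_h)=\tfrac12\big\|e(U_h)\one_{\R^N\sm D_h}+g(t)\big\|^2+o(1).
\end{equation}

\subsection{Compactness, Korn inequality and density}
In the next three statements $O\subset\R^N$ is a bounded, connected, Lipschitz open set.

\begin{thm}[{\cite[Theorem 1.1]{CC}}]\label{thm:CC}
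Let $v_n\in GSBD^2(O)$, with $\|e(v_n)\|_{L^2}+\HH(J_{v_n})$ bounded. Up to a subsequence, there are a Caccioppoli partition $(P_j)$ of $O$, rigid motions $a_n^j$ and $u\in GSBD^2(O)$ such that $|a_n^i-a_n^j|\to\infty$ a.e.\ for $i\ne j$, $v_n-a^j_n\to u$ a.e.\ in $P_j$, $e(v_n)\wto e(u)$ in $L^2$, and
$$
\HH\Big(J_u\cup\bigcup_j(O\cap\partial^*P_j)\Big)\le\liminf_n\HH(J_{v_n}).
$$
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{CCS}}]\label{thm:CCS}
There is a constant $C$, invariant under similarities of $O$, such that for every $v\in GSBD^2(O)$ there are a set $\omega\subset O$ of finite perimeter and a rigid motion $a$ with
$$
\HH(\partial^*\omega)+|\omega|^{\frac{N-1}N}\le C\HH(J_v),\qquad\|v-a\|_{L^2(O\sm\omega)}\le C\operatorname{diam}(O)\|e(v)\|_{L^2(O)}.
$$
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{CCd}}]\label{thm:density}
For every $v\in GSBD^2(O)$ there are bounded functions $v_n\in SBV^2(O;\R^N)$ such that $J_{v_n}$ is closed in $O$ and contained in finitely many closed pieces of $C^1$ hypersurfaces, $v_n\in W^{1,\infty}(O\sm J_{v_n})$, $v_n\to v$ in measure, $e(v_n)\to e(v)$ in $L^2$ and $\HH(J_{v_n}\triangle J_v)\to0$.
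\end{thm}

\section{The mesh}\label{sec:mesh}

\subsection{Construction}
Let $L=20\sqrt N$ and let $(\nu_k)$ be a dense sequence of pairwise non-parallel unit vectors. Let $s_k$ be the least sine of the angles between two of $\nu_1,\dots,\nu_k$, with $s_1=1$. We consider the locally finite family of hyperplanes
\begin{equation}\label{eq:planes}
\{x\cdot\nu_k=j^3\},\qquad k\ge1,\quad j\in\Z,\quad|j|\ge L+(k/s_k)^4 .
\end{equation}
Parallel hyperplanes of the family are more than $4L$ apart. The \emph{junction zone} $Z$ is the set of points within distance $2L$ of two of these hyperplanes.

For each hyperplane $H$ of the family we choose orthonormal coordinates $(y,t)\in H\times\R$, and call $\Lambda_H$ the corresponding integer lattice. A point $x\in\Lambda_H\cap H$ is \emph{split} if it is at distance at least $L$ from all the other hyperplanes. We then set $x^\pm=(x,\pm\tau/2)$, where $\tau>0$ is a small parameter. A \emph{tile} is a closed unit $(N-1)$-cube $q$ of $\Lambda_H\cap H$ with at least one split vertex. It is \emph{full} if all its vertices are split, and its \emph{prism} is then $q\times[-\tau/2,\tau/2]$. It is \emph{inner} if the $3^{N-1}$ unit cubes of $\Lambda_H\cap H$ which meet it are full tiles; their union is denoted by $q^*$.

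\begin{prop}\label{prop:mesh}
There are $\tau_0$ and $C$, depending only on $N$, such that for $\tau\le\tau_0$ there is a mesh $\mathbf T^\tau$, made of \emph{regular} and \emph{thin} simplices, with the following properties.
\begin{itemize}
\item[(i)] All simplices have diameter at most $C$. Regular ones have volume at least $1/C$, and thin ones at least $\tau/C$. Every vertex belongs to a regular simplex.
\item[(ii)] Every thin simplex lies in $q\times[-\tau/2,\tau/2]$ for some tile $q$. If $q$ is full, the boxes $q\times\pm[\tau/2,1]$ are unions of regular simplices, and the prism of $q$ is the union of the thin simplices
\begin{equation}\label{eq:thin}
[x_1^-,\dots,x_i^-,x_i^+,\dots,x_N^+],\qquad1\le i\le N,
\end{equation}
where $[x_1,\dots,x_N]$ runs through a triangulation of $q$ without new vertices. These triangulations agree on common faces.
\item[(iii)] In the ball $B_R$ centered at the origin, as $R\to\infty$, the simplices meeting $Z$ have total volume $o(R^{N-1})$ and the thin simplices have total volume $o(R^N)$.
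\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: a triangulation without layers.} Let $V_0$ be the set of the points $x\in\Lambda_H$, with $H$ in the family, which are within distance $2\sqrt N$ of $H$ and at distance at least $L/2$ from the other hyperplanes. Points of $V_0$ coming from different hyperplanes are at least $8\sqrt N$ apart. Let $Y$ be a maximal set of points at distance at least $\sqrt N$ from each other and from $V_0$. We enumerate $Y$ and replace each $y\in Y$ in turn by a point $y'\in B_{1/4}(y)$. We require $y'$ to be at distance at least $c_0$ from every proper affine subspace spanned by points of $B_{4\sqrt N}(y)$ which belong to $V_0$ or have already been chosen. There are at most $C(N)$ such subspaces, so this is possible for some $c_0=c_0(N)>0$.

Let $V$ be the union of $V_0$ and of the points $y'$. Every point of $\R^N$ is within $\sqrt N+1/4$ of $V$, so the cells of the Delaunay subdivision of $V$ are convex polytopes of diameter at most $3\sqrt N$. We subdivide this cell complex into simplices without adding vertices \cite[Chapter 2]{RoS}. In such a simplex, the vertices in $V_0$ belong to a single lattice. If there are $k+1$ of them, they span a face of $k$-volume at least $1/k!$. Each of the other vertices, taken in the order of their choice, is at distance at least $c_0$ from the span of the preceding ones. The volume of the simplex is therefore at least $c(N)>0$.

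Let $Q$ be a unit cube of $\Lambda_H$ with a split vertex. Each point of its closed circumscribed ball is within $\sqrt N/2$ of a point of $V_0\cap\Lambda_H$. This ball thus contains no point $y'$ and no point of $V_0$ from another lattice. Hence $Q$ is a Delaunay cell, and so it is a union of simplices.

\medskip\noindent\textbf{Step 2: insertion of the layers.} Fix $H$ and let $p$ be the continuous piecewise affine function equal to $1$ at the split points of $H$ and to $0$ at the other vertices. Every simplex on which $p\not\equiv0$ lies on one side of $H$. We apply to the half-space $\{\pm t\ge0\}$ the map $(y,t)\mapsto(y,t\pm\tau p(y,t)/2)$. For $\tau\le\tau_0(N)$ it is a homeomorphism onto its image, affine on each simplex, with gradient close to the identity. The images of the simplices are the regular simplices. For a full tile $q$, the cube $q\times\pm[0,1]$ is mapped onto $q\times\pm[\tau/2,1]$.

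This opens the gap $\{|t|\le\tau p(y,0)/2\}$. Fix a total order on the vertices and put $x^\pm=x$ if $x$ is not split. Over each ordered $(N-1)$-simplex $\sigma=[x_1,\dots,x_N]$ contained in a tile, the gap is tiled by the simplices \eqref{eq:thin} for which $x_i$ is split. They have volume $\tau|\sigma|/N$, and they are the thin simplices. The tiling induced over a face of $\sigma$ depends only on that face, so the result is face-to-face. Different hyperplanes do not interfere, since the supports of their functions $p$ are disjoint. This proves (i) and (ii).

\medskip\noindent\textbf{Step 3: proof of (iii).} Let $k$ be the largest index of a hyperplane \eqref{eq:planes} meeting $B_{2R}$. Then $k/s_k\le CR^{1/12}$, and at most $CkR^{1/3}$ hyperplanes meet $B_{2R}$. The thin simplices in $B_R$ therefore have volume at most $CR^{N-1+5/12}$. A simplex meeting $Z$ lies within distance $C$ of two non-parallel hyperplanes. In $B_R$ such simplices have volume at most $Ck^2R^{2/3}R^{N-2}/s_k\le CR^{N-7/6}$.
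\end{proof}

The value $\tau=\tau(N)$ is fixed in Lemma \ref{lem:reduction} below, and \emph{the mesh of Theorem \ref{thm:main} is $\mathbf T=\tau^{-1}\mathbf T^\tau$}. We use the same terminology for $\mathbf T_h$. Its tiles have side $h/\tau$ and its prisms have thickness exactly $h$. We denote by $Z_h$ the union of the simplices of $\mathbf T_h$ which meet $(h/\tau)Z$. By (iii), in any bounded set,
\begin{equation}\label{eq:sparse}
Z_h\text{ has volume }o(h)\qquad\text{and}\qquad\text{the thin simplices have total volume }o(1).
\end{equation}

\subsection{Discretization of sets}
We shall need to turn a set of finite perimeter into a set of vertices, with no charge for the part of its boundary that lies on given tiles.

\begin{lem}\label{lem:colour}
Let $\Gamma$ be a possibly empty union of inner tiles of $\mathbf T_h$, let $P(\Gamma)$ be the union of their prisms, and let $E\subset\R^N$ have finite perimeter. Give a simplex $T$ the colour $1$ if $|T\cap E|>|T|/2$, and the colour $0$ otherwise. Give each vertex $z$ the colour $\varphi(z)$ of some regular simplex containing it. Then there is a union of simplices $M$ such that each simplex not contained in $M\cup P(\Gamma)$ has the same colour as all its vertices, and
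$$
|M\cap O|\le C(N)\,h\,\HH(O'\cap\partial^*E\sm\Gamma)\qquad\text{for every open set }O.
$$
\end{lem}

\begin{proof}
Call a facet \emph{critical} if it is shared by two simplices $T_1,T_2\not\subset P(\Gamma)$ of different colours. The interior of $T_1\cup T_2$ does not meet $\Gamma$. By the relative isoperimetric inequality, it contains a part of $\partial^*E$ of measure at least $ch^{N-1}$. These interiors have bounded overlap, so the union $M$ of the simplices within distance $Ch$ of a critical facet satisfies the estimate.

It remains to check that two simplices $T_1,T_2\not\subset P(\Gamma)$ with a common vertex $z$ are joined, within distance $Ch$, by a chain of simplices not contained in $P(\Gamma)$, consecutive ones sharing a facet. If $z\notin P(\Gamma)$, we use the simplices containing $z$. Otherwise $z=x^\pm$ and all the tiles containing $x$ are full. The boxes of Proposition \ref{prop:mesh}(ii) over these tiles, on the side of $z$, have a convex union. Each of $T_1,T_2$ lies either in this union, or in a prism not contained in $P(\Gamma)$, which is convex and shares a facet with one of the boxes.
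\end{proof}

\begin{defn}\label{def:cut}
An \emph{$\e$-cut} of $Q_r(x)$ is a map $\varphi$ from the vertices in $Q_r(x)$ to $\{0,1\}$ which equals $1$ where $y_N\le-\e r$, and equals $0$ where $y_N\ge\e r$ and outside $\O$. Its \emph{interface} $\I(\varphi)$ is the union of the simplices contained in $Q_r(x)$ on whose vertices $\varphi$ is not constant.

A sequence $F_h$ of unions of simplices \emph{separates along} a rectifiable set $K\subset\overline\O$ if, for almost every $x\in K$, every $\e>0$ and all small $r$, there are for small $h$ some $\e$-cuts $\varphi_h$ of $Q_r(x)$ with
\begin{equation}\label{eq:separates}
|\I(\varphi_h)\sm F_h|\le\e hr^{N-1}.
\end{equation}
\end{defn}

For instance, $\Sigma_h$ separates along $\Sigma$: at a relatively interior point of $\Sigma$, take $\varphi_h=\one_\O$. The layers provide cuts in every position.

\begin{lem}\label{lem:flat}
Assume that $\overline{Q_r(x)}\cap\{y_N\le-\e r/4\}\subset\O$, with $\e<1/10$. For small $h$ there is an $\e$-cut $\varphi_h$ of $Q_r(x)$ with $|\I(\varphi_h)|\le(1+\e)hr^{N-1}$.
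\end{lem}

\begin{proof}
Choose $\nu_k$ close to $\nu(x)$ and a hyperplane $H_0=\{y\cdot\nu_k=b\}$ whose trace on $\overline{Q_r(x)}$ lies in $\{-\e r<y_N<-\e r/2\}$ and has area less than $(1+\e)r^{N-1}$. There are integers $j_h$, admissible in \eqref{eq:planes}, such that $(h/\tau)j_h^3\to b$. Let $H_h$ be the corresponding hyperplane of $\mathbf T_h$. Set $\varphi_h=1$ at the vertices strictly below $H_h$ and $\varphi_h=0$ at the others. A simplex of $\I(\varphi_h)$ meets $H_h$, so it lies in $Z_h$ or in the prism of a full tile of $H_h$. Prisms have thickness $h$, and we conclude by \eqref{eq:sparse}.
\end{proof}

\section{Compactness and lower bound}\label{sec:lower}
Pieces which break off may move to infinity. The following notion takes this into account.

\begin{defn}\label{def:conv}
A sequence $(U_h,D_h)\in X_h$ is \emph{bounded} if $\int_{\R^N\sm D_h}|e(U_h)|^2dx+|D_h|/h$ is bounded. It \emph{converges} to $u\in X$ if in addition:
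\begin{itemize}
\item[-] $h^{-1}\one_{D_h}dx\wto\mu$ and $|e(U_h)|^2\one_{\R^N\sm D_h}dx\wto\lambda$ weakly*, for some measures $\mu$ and $\lambda$;
\item[-] there are a Caccioppoli partition $(P_j)$ of $B$, with $B\sm\O\subset P_1$ and $B\cap\partial^*P_j\subset J_u$, and rigid motions $a_h^j$, with $a_h^1=0$, such that $U_h-a_h^j\to u$ in measure on $P_j$;
\item[-] for $i\ne j$, $\ell_h^{ij}:=\sup_B|a^i_h-a^j_h|\to\infty$ and $(a_h^i-a_h^j)/\ell_h^{ij}$ converges to a rigid motion $a^{ij}\ne0$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:lower}
Every bounded sequence has a convergent subsequence. If $U_h$ converges in measure, one can take $P_1=B$. For every convergent sequence,
$$
e(U_h)\one_{\R^N\sm D_h}\wto e(u)\quad\text{weakly in }L^2\qquad\text{and}\qquad\mu\ge\HH\res J_u .
$$
\end{prop}

The proof rests on the next lemma, where $D^{\rm reg}$ denotes the union of the regular simplices of $D$.

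\begin{lem}\label{lem:reduction}
If $\tau=\tau(N)$ is small enough, the following holds for every $\delta\in(0,1)$. Let $U$ be continuous and affine on the simplices of $\mathbf T_h$, and let $D\supset Z_h$ be a union of simplices. Then there are a piecewise Lipschitz function $v$, equal to $U$ on the regular simplices not contained in $D$, and a union $\Gamma$ of inner tiles with $P(\Gamma)\subset D$, such that for every open set $O$
\begin{align}
\int_O|e(v)|^2dx&\le C\int_{O'\sm D}|e(U)|^2dx,\label{eq:red1}\\
\HH(O\cap J_v\sm\Gamma)&\le\delta\,\HH(O'\cap\Gamma)+\frac{|O'\cap D^{\rm reg}|}{2h},\label{eq:red2}\\
\HH(O\cap\Gamma)+\frac{|O\cap D^{\rm reg}|}h&\le\frac{|O'\cap D|}h.\label{eq:red3}
\end{align}
The constant $C$, and the one in the definition of $O'$, depend only on $N$ and $\delta$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
We may assume that $\mu$ and $\lambda$ exist. Fix $\delta$ and let $v_h$ be given by Lemma \ref{lem:reduction} for $U_h$ and $D_h\cup Z_h$. By \eqref{eq:sparse}, $|B\cap\{v_h\ne U_h\}|\to0$. Moreover $e(v_h)$ is bounded in $L^2(B)$, and for every ball $O\subset B$
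\begin{equation}\label{eq:jumpvh}
\limsup_h\HH(O\cap J_{v_h})\le(1+\delta)\mu(\overline O).
\end{equation}
We apply Theorem \ref{thm:CC} to $v_h$ in $B$. On a piece $P_j$ which meets $B\sm\O$ in positive measure, $a_h^j$ converges. There is thus exactly one such piece, say $P_1$, and we may assume that $a_h^1=0$ and $u=0$ outside $\O$. For the same reason there is only one piece if $U_h$ converges in measure. For $j\ge2$ we successively add to $u$ on $P_j$ a constant vector of norm at most $1$, which we subtract from $a_h^j$. By avoiding countably many values at each step, we obtain $B\cap\partial^*P_j\subset J_u$ for all $j$. A diagonal argument gives the limits $a^{ij}$.

Consider now any convergent sequence, and apply Theorem \ref{thm:CC} to a subsequence of $v_h$ in a ball $O\subset B$. If a new piece and an old piece overlap in positive measure, the difference of their rigid motions converges. Hence the new partition is the trace of the old one, and the new limit differs from $u$ by a rigid motion on each piece. Therefore $e(v_h)\wto e(u)$ in $L^2(O)$ and, by \eqref{eq:jumpvh}, $\HH(O\cap J_u)\le(1+\delta)\mu(\overline O)$. Since $O$ and $\delta$ are arbitrary, $\mu\ge\HH\res J_u$. Finally, $e(v_h)-e(U_h)\one_{\R^N\sm D_h}$ is bounded in $L^2(B)$ and vanishes outside a set whose measure tends to zero, so it converges weakly to zero.
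\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reduction}]
By scaling we work in $\mathbf T^\tau$, that is, with $h=\tau$. In this proof the constants $C$, $C_1$ and $m$ depend only on $N$, and not on $\tau$. Let $n>m$ be an integer to be chosen. For a tile $q$, we denote by $\mathcal O_q$ any quantity bounded by a constant times the $L^2$ norm of $e(U)$ on the part of $\R^N\sm D$ within bounded distance of $q$. This constant and this distance may depend on $N$, $\tau$ and $n$.

\medskip\noindent\textbf{Step 1: local rigid motions.} A tile $q$ is \emph{bad} if $\dist(q,D^{\rm reg})\le2\sqrt N$, and \emph{good} otherwise. A good tile is inner. Indeed, if $q^*$ had a lattice point $x$ which is not split, then $(x,\tau)$ would belong to $Z$ and to a regular simplex, which lies in $D$. A good tile is \emph{open} if its prism is contained in $D$, and \emph{pinned} otherwise. We let $\Gamma$ be the union of the open tiles. Then \eqref{eq:red3} holds.

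If $q$ is good, the boxes $q^*\times\pm[\tau/2,1]$ contain no simplex of $D$. By Korn's inequality and \eqref{eq:remez}, there are rigid motions $a_q^\pm$ such that $U-a_q^\pm=\mathcal O_q$ uniformly on these boxes. If two good tiles $q,\tilde q$ meet, their boxes overlap, so that
\begin{equation}\label{eq:neighbours}
a_q^\pm-a_{\tilde q}^\pm=\mathcal O_q\quad\text{in $C^1$, on bounded neighborhoods of $q$.}
\end{equation}
Let $d_q=a_q^+-a_q^-$, let $W_q=\nabla d_q$, and let $y_q$ be the center of $q$.

\medskip\noindent\textbf{Step 2: pinned tiles are hinges.} We claim that, for a pinned tile,
\begin{equation}\label{eq:hinge}
|d_q(y_q)|\le C_1|W_q|+\mathcal O_q .
\end{equation}
Let $T\not\subset D$ be a simplex \eqref{eq:thin} in the prism of $q$, and let $b$ be a rigid motion with $U-b=\mathcal O_q$ on $T$. Set $b^\pm=b-a_q^\pm$ and $W^\pm=\nabla b^\pm$, so that $d_q=b^--b^+$ and $W_q=W^--W^+$. We have $b^+(x_l^+)=\mathcal O_q$ for $l\ge i$ and $b^-(x_l^-)=\mathcal O_q$ for $l\le i$. Thus $W^+(x_l-x_i)=\mathcal O_q$ for $l>i$ and $W^-(x_l-x_i)=\mathcal O_q$ for $l<i$. Consequently
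$$
|W^\pm(x_l-x_i)|\le C|W_q|+\mathcal O_q\qquad\text{for both signs and all }l.
$$
The vectors $x_l-x_i$, $l\ne i$, form a basis of $\R^{N-1}$ with entries in $\{0,\pm1\}$. Moreover, every skew-symmetric matrix satisfies
\begin{equation}\label{eq:skew}
|W|\le\sqrt{2N}\max_{j\le N-1}|We_j| .
\end{equation}
Hence $|W^\pm|\le C|W_q|+\mathcal O_q$. Since $d_q(x_i)=b^-(x_i)-b^+(x_i)=\frac\tau2(W^-+W^+)e_N+\mathcal O_q$, the claim follows.

Fix an integer $m\ge\sqrt{2N}(2C_1+1)$. For a pinned tile $q$, let $j=j(q)$ realize the maximum in \eqref{eq:skew} for $W_q$. We call $q$ \emph{anchored} if, for some $k\in[m,n]$, the tiles $q+e_j,\dots,q+ke_j$ are good and the last one is pinned. We call $q$ \emph{loose} otherwise. If $q$ is anchored, we use \eqref{eq:hinge} for $q$ and $q+ke_j$, together with \eqref{eq:neighbours}, and get
$$
(2C_1+1)|W_q|\le k|W_qe_j|=|d_q(y_q+ke_j)-d_q(y_q)|\le2C_1|W_q|+\mathcal O_q .
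$$
Thus $W_q=\mathcal O_q$ and, by \eqref{eq:hinge},
\begin{equation}\label{eq:anchored}
d_q=\mathcal O_q\quad\text{on every anchored tile }q.
\end{equation}

\medskip\noindent\textbf{Step 3: counting loose tiles.} Fix $j$ and consider the loose tiles $q$ with $j(q)=j$. Let $\hat q$ be the last pinned tile among $q,q+e_j,\dots,q+(m-1)e_j$ which can be reached from $q$ through good tiles. The map $q\mapsto\hat q$ is at most $m$-to-one. Since $q$ is loose, either the $n-m$ tiles following $\hat q$ in the direction $e_j$ are open, or the first of them which is not open is bad. In the first case, the runs of open tiles attached to different tiles $\hat q$ are disjoint. In the second case, different tiles $\hat q$ give different bad tiles. Summing over $j$,
$$
\#\{\text{loose tiles meeting }O\}\le Nm\Big(\frac{\#\{\text{open tiles in }O'\}}{n-m}+\#\{\text{bad tiles in }O'\}\Big).
$$
We choose $n$ such that $Nm\le\delta(n-m)$. Note also that at most $C$ tiles lie within distance $2\sqrt N$ of a given simplex. By Proposition \ref{prop:mesh}(i), the number of bad tiles and of simplices of $D^{\rm reg}$ which come near $O$ is then at most $C|O'\cap D^{\rm reg}|$.

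\medskip\noindent\textbf{Step 4: definition of $v$.} We set $v=0$ on $D^{\rm reg}$ and on the thin simplices over bad tiles, and $v=U$ on the other regular simplices. For each vertex $x$ of a good tile, choose a good tile $q(x)\ni x$, anchored if possible. Let $z^\pm(x)=a^-_{q(x)}(x)$ if $q(x)$ is anchored, and $z^\pm(x)=a^\pm_{q(x)}(x)$ otherwise. Extend $z^\pm$ to the good tiles by piecewise affine interpolation. On their prisms we set
$$
v(y,t)=\frac{2|t|}\tau\,U(y,\pm\tau/2)+\Big(1-\frac{2|t|}\tau\Big)z^\pm(y)\qquad\text{for }0<\pm t<\tau/2 .
$$
By \eqref{eq:neighbours} and \eqref{eq:anchored}, $z^\pm-a_q^\pm=\mathcal O_q$ on each good tile $q$. The same holds for $U-a_q^\pm$ on $q\times\{\pm\tau/2\}$. As $a_q^\pm$ is affine, $\nabla(v-a_q^\pm)=\mathcal O_q$ on each half of the prism. This gives \eqref{eq:red1} by bounded overlap.

On anchored tiles $z^+=z^-$. Hence $J_v\sm\Gamma$ is contained in the union of the loose tiles and of the boundaries of the simplices on which we have set $v=0$. By Step 3,
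$$
\HH(O\cap J_v\sm\Gamma)\le\delta\,\HH(O'\cap\Gamma)+C|O'\cap D^{\rm reg}| ,
$$
with $C$ independent of $\tau$ and $\delta$. We fix $\tau\le\tau_0$ with $C\le1/(2\tau)$. Since $h=\tau$, this is \eqref{eq:red2}.
\end{proof}

\section{Local modifications and upper bound}\label{sec:upper}
The next result removes the damage which concentrates on a given rectifiable set. It then restores the jump at the cost of a flat crack, or at no cost where an already damaged set $F_h$ separates.

\begin{prop}\label{prop:surgery}
Let $(U_h,D_h)$ converge to $u$. Let $F_h\subset B$ be unions of simplices which separate along a possibly empty rectifiable set $K$, and assume that $h^{-1}\one_{D_h\sm F_h}dx\wto\mu'$. Let $S\subset\overline\O$ be rectifiable, and let $\theta'$ be the density of $\mu'$ on $S$. For every $\eta>0$ there are $(\tilde U_h,\tilde D_h)\in X_h$ such that $\limsup_h|\{\tilde U_h\ne U_h\}|\le\eta$ and
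\begin{align}
\limsup_h\ \sup_t\big(\W_h(t,\tilde U_h,\tilde D_h)-\W_h(t,U_h,D_h)\big)&\le\eta,\label{eq:surg1}\\
\limsup_h\frac{|\tilde D_h\sm F_h|}h&\le\mu'(\R^N)-\int_S\theta'\,d\HH+\HH(S\cap J_u\sm K)+\eta.\label{eq:surg2}
\end{align}
\end{prop}

\begin{proof}
Fix $\e\in(0,1/10)$ and a point $x\in S$, outside a negligible set. We write $Q=Q_r(x)$ and
$$
Q^i=Q\cap\{|y_N|<i\e r\}\quad(i=1,2),\qquad R^\pm=Q\cap\{\pm y_N>\e r\}.
$$
The symbol $o(\cdot)$ refers to the limit $h\to0$ followed by $r\to0$. For small $r$ we have $\overline Q\subset\O$ if $x\in\O$, and $\overline Q\cap\partial\O\subset\{|y_N|<\e r/4\}$ if $x\in\partial\O$. By \eqref{eq:blowup},
\begin{equation}\label{eq:offslab}
(\mu+\lambda)(\overline{R^\pm})=o(r^{N-1}),\qquad\mu'(Q^1)=\theta'(x)r^{N-1}+o(r^{N-1}).
\end{equation}

\medskip\noindent\textbf{Step 1: rigid motions on both sides.} The jump set of $U_h\one_{\R^N\sm D_h}$ in $R^\pm$ has measure at most $C|D_h\cap(R^\pm)'|/h=o(r^{N-1})$. Theorem \ref{thm:CCS} gives sets $\omega^\pm\subset R^\pm$ and rigid motions $a^\pm$, depending on $h$, with
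\begin{equation}\label{eq:kornpm}
\HH(\partial^*\omega^\pm)=o(r^{N-1}),\qquad|\omega^\pm|=o(r^N),\qquad\int_{R^\pm\sm(\omega^\pm\cup D_h)}|U_h-a^\pm|^2dx=o(r^{N+1}).
\end{equation}
If $x\in\partial\O$, then $U_h=0$ on $R^+$ and we take $a^+=0$, $\omega^+=\emptyset$.

We claim that
\begin{equation}\label{eq:heal}
\sup_Q|a^+-a^-|^2=o(r)\qquad\text{if }x\notin J_u .
\end{equation}
Almost every $x\in S\sm J_u$ is a point of density one of some piece $P_j$ \cite[Theorem 4.17]{AFP}, and satisfies $\HH(J_u\cap Q)+\int_Q|e(u)|^2dx=o(r^{N-1})$. Theorem \ref{thm:CCS}, applied to $u$ in $Q$, gives a rigid motion $b$ such that $|u-b|^2$ has integral $o(r^{N+1})$ outside a set of measure $o(r^N)$. By Chebyshev's inequality, $U_h-a^\pm$, $U_h-a_h^j-u$ and $u-b$ are all $o(r^{1/2})$ on at least half of $R^\pm$. By \eqref{eq:remez}, $a^\pm-a_h^j-b=o(r^{1/2})$ on $Q$ for both signs, which proves the claim.

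\medskip\noindent\textbf{Step 2: the modification in $Q$.} We apply Lemma \ref{lem:colour} with $\Gamma=\emptyset$ and $E=\omega^\pm$. It gives sets $M^\pm$ with $|M^\pm|/h=o(r^{N-1})$. Let $\hat U$ be the piecewise affine function equal to $a^\pm$ at the vertices of colour $1$ for $\omega^\pm$, and to $U_h$ at all other vertices. On a simplex not contained in $M^+\cup M^-$, the function $\hat U$ is either rigid or equal to $U_h$. If such a simplex $T$ lies in $R^\pm$, then either $\hat U=a^\pm$ on $T$, or $\hat U=U_h$ on $T$ and $|T\sm\omega^\pm|\ge|T|/2$. So \eqref{eq:remez} and \eqref{eq:kornpm} yield
\begin{equation}\label{eq:sumT}
\sum_{T\subset R^\pm,\ T\not\subset D_h\cup M^+\cup M^-}|T|\sup_T|\hat U-a^\pm|^2=o(r^{N+1}).
\end{equation}

We now choose a function $\varphi$ on the vertices in $Q$, and a set $\I$, as follows.
\begin{itemize}
\item[(a)] If $x\notin J_u$, then $\varphi$ is the continuous function of $y_N$ equal to $1$ for $y_N\le-\e r$, to $0$ for $y_N\ge-\e r/2$, and affine in between. We set $\I=\emptyset$.
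\item[(b)] If $x\in J_u\sm K$, then $\varphi$ is the cut of Lemma \ref{lem:flat}, and $\I=\I(\varphi)$.
\item[(c)] If $x\in J_u\cap K$, then $\varphi$ is a cut satisfying \eqref{eq:separates}, and $\I=\I(\varphi)$.
\end{itemize}
Let $\psi$ be a function of $y_N$ with values in $[0,1]$, equal to $0$ for $|y_N|\le5\e r/4$ and to $1$ for $|y_N|\ge7\e r/4$, with $|\psi'|\le2/(\e r)$. We define $\tilde U_h$ by its values at the vertices:
$$
\tilde U_h=a^++\varphi\,(a^--a^+)+\psi\,(\hat U-a^\pm)\quad\text{in }Q^2,\qquad\tilde U_h=\hat U\quad\text{outside }Q^2,
$$
where $\pm$ is the sign of $y_N$. This function vanishes at the vertices outside $\O$. Indeed, if $x\in\partial\O$, the vertices of $Q^2$ outside $\O$ satisfy $\varphi=0$, $a^+=0$ and $\psi\hat U=0$.

We obtain $\tilde D_h$ from $D_h$ by first removing the simplices contained in $Q^1$. We then add $\I$, $M^+$, $M^-$ and the simplices meeting the wall $\partial Q\cap\{|y_N|\le3\e r\}$. The latter have volume at most $C(N)\e hr^{N-1}$. By \eqref{eq:offslab}, the quantity $|D_h\sm F_h|/h$ increases, in the limit $h\to0$, by at most
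\begin{equation}\label{eq:localcost}
\big(f(x)+C(N)\e+o(1)\big)r^{N-1},\qquad\text{where }f:=\one_{J_u\sm K}-\theta' .
\end{equation}

Let $G_h\subset Q'$ be the union of the simplices on which $(\tilde U_h,\tilde D_h)$ differs from $(U_h,D_h)$. We claim that
\begin{equation}\label{eq:localenergy}
\int_{G_h\sm\tilde D_h}|e(\tilde U_h)|^2dx=o(r^{N-1}).
\end{equation}
Let $T\subset G_h$ with $T\not\subset\tilde D_h$. If $T$ is not contained in $Q^2$, then $\tilde U_h=\hat U$ on $T$ and this function is rigid. If $T\subset Q^2$ and $\psi$ vanishes at its vertices, then $\tilde U_h$ is rigid on $T$ in cases (b) and (c). In case (a) we have $|e(\tilde U_h)|\le C\sup_Q|a^+-a^-|/(\e r)$ on $T$, and we use \eqref{eq:heal}. In the remaining case $T\subset R^\pm$, $T\not\subset D_h$, and $\tilde U_h$ is the interpolation of $a^\pm+\psi(\hat U-a^\pm)$. Freezing $\psi$ at one vertex gives
$$
|e(\tilde U_h)|\le|e(U_h)|+\frac C{\e r}\sup_T|\hat U-a^\pm|\quad\text{on }T,
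$$
and we use \eqref{eq:offslab} and \eqref{eq:sumT}. This proves \eqref{eq:localenergy}.

\medskip\noindent\textbf{Step 3: covering.} For almost every $x\in S$ and all small $r\le\e$, the following hold. The terms $o(1)r^{N-1}$ in \eqref{eq:localcost} and \eqref{eq:localenergy} are at most $\e r^{N-1}$. Moreover $r^{N-1}\le2\HH(S\cap\overline Q)$ and $f(x)r^{N-1}\le\int_{S\cap\overline Q}f\,d\HH+\e r^{N-1}$. By Vitali's covering theorem for Hausdorff measures \cite[Theorem 1.10]{Fa}, there are finitely many disjoint closed cubes of this kind such that the integral of $|f|$ over the uncovered part of $S$ is at most $\e$. For small $h$ the corresponding modifications do not interfere, and we perform all of them. By \eqref{eq:localcost},
$$
\limsup_h\frac{|\tilde D_h\sm F_h|}h\le\mu'(\R^N)+\int_Sf\,d\HH+C\e\big(1+\HH(S)\big).
$$
On the union $G_h$ of the modified simplices, $\limsup_h\big(|G_h|+\int_{G_h\sm\tilde D_h}|e(\tilde U_h)|^2dx\big)\le C\e\HH(S)$. Since the elastic energy density is nonnegative and $\nabla w_h$ is bounded, the result follows for $\e$ small enough.
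\end{proof}

\begin{prop}\label{prop:recovery}
Let $v\in X$, let $\eta>0$, and let $F_h\subset B$ separate along $K$. Along a subsequence of any sequence $h\to0$, there are $(V_h,D_h)\in X_h$ with $D_h\supset F_h$ such that $\limsup_h|\{|V_h-v|>\eta\}|\le\eta$ and
$$
\limsup_h\ \sup_t\big(\W_h(t,V_h,D_h)-\W(t,v)\big)\le\eta,\qquad\limsup_h\frac{|D_h\sm F_h|}h\le\HH(J_v\sm K)+\eta .
$$
\end{prop}

\begin{proof}
Let $v_n$ be given by Theorem \ref{thm:density} in $B$. Set $S_n=(J_{v_n}\cap\overline\O)\cup\partial\O$ and $S=J_v\cup\partial\O$, so that $\HH(S_n\triangle S)\to0$. Let $U_{n,h}$ interpolate $v_n\one_\O$, with the value zero at the vertices on $S_n$, and let $D_{n,h}$ be the union of the simplices meeting $S_n$.

Fix $n$ and let $h\to0$. Outside $D_{n,h}$ the gradients of $U_{n,h}$ are bounded, and they converge at the points of differentiability of $v_n\one_\O$. Thus $U_{n,h}\to v_n\one_\O$ in measure and $e(U_{n,h})\one_{\R^N\sm D_{n,h}}\to e(v_n)\one_\O$ in $L^2$. The compact subsets of $S_n$ have Minkowski content equal to their $\HH$ measure \cite[Theorem 2.106]{AFP}. Hence $|D_{n,h}|/h$ is bounded, and every weak* limit of $h^{-1}\one_{D_{n,h}}dx$ is at most $C(N)\HH\res S_n$.

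Letting $n=n(h)\to\infty$ slowly and passing to a subsequence, we obtain a sequence in $X_h$ which converges to $v$ with $P_1=B$. Its strains outside the damaged sets converge strongly, and $\mu\le C\HH\res S$. By \eqref{eq:Wh}, its elastic energies converge to $\W(t,v)$ uniformly in $t$. We may assume that the measure $\mu'$ of Proposition \ref{prop:surgery} exists. Since $\mu'\le\mu$, we have $\mu'(\R^N)=\int_S\theta'd\HH$. It remains to apply that proposition and to add $F_h$ to the damaged sets, which does not increase $\W_h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:static}]
\emph{Lower bound.} Let $U_h\to u$ in measure, with $\mathcal F_h(U_h)$ bounded, and let $D_h$ be optimal. Since $|\Sigma_h|\le Ch$, the sequence $(U_h,D_h)$ is bounded. By Proposition \ref{prop:lower} and \eqref{eq:Wh}, $u\in X$ and $\liminf_h\W_h(0,U_h,D_h)\ge\W(0,u)$. Since $\Sigma$ is closed, the same proposition gives $\liminf_h|D_h\sm\Sigma_h|/h\ge\HH(J_u\sm\Sigma)$.

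\emph{Upper bound.} Apply Proposition \ref{prop:recovery} with $F_h=\Sigma_h$ and $K=\Sigma$. As $\eta$ and the sequence $h\to0$ are arbitrary, this bounds the $\Gamma$-upper limit.
\end{proof}

\section{Separation at points of small excess}\label{sec:separation}

\begin{prop}\label{prop:separation}
For every $\e>0$ there is $\gamma=\gamma(N,\e)>0$ with the following property. Let $(U_h,D_h)$ converge to $u$, and let $\theta$ be the density of $\mu$ on $J_u$. For almost every $x\in J_u$ such that $\theta(x)<1+\gamma$, and for all small $r$, there are for small $h$ some $\e$-cuts $\varphi_h$ of $Q_r(x)$ with $|\I(\varphi_h)\sm D_h|\le\e hr^{N-1}$.
\end{prop}

We use the following Lipschitz approximation lemma, in which $q_0=(-\frac12,\frac12)^{N-1}$ and points are written $(y',t)$.

\begin{lem}\label{lem:graph}
For every $\sigma\in(0,1/4)$ there is $\gamma_0=\gamma_0(N,\sigma)>0$ such that the following holds. Let $v$ be piecewise Lipschitz on $q_0\times(-\frac12,\frac12)$, let $\zeta=v\cdot e_N$, and assume that
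\begin{equation}\label{eq:hypgraph}
\HH(J_v)\le1+\gamma_0,\qquad\int|e(v)|^2dx\le\gamma_0,\qquad\big|\{|\zeta-\one_{\{t<0\}}|>\gamma_0\}\big|\le\gamma_0 .
\end{equation}
Then there are a set $G\subset q_0$ with $|q_0\sm G|\le\sigma$ and a $16$-Lipschitz function $f:q_0\to[-\sigma,\sigma]$ such that, for every $y'\in G$,
$$
(y',f(y'))\in J_v\qquad\text{and}\qquad|\zeta(y',t)-\one_{\{t<f(y')\}}|\le\sigma\quad\text{for a.e. }t.
$$
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:separation}]
In this proof the constants $C$ depend only on $N$. Let $\sigma$ be a small multiple of $\min(\e,1)$, and let $\gamma$ be a small multiple of $\min(\sigma,\gamma_0)$. Let $v_h$ and $\Gamma_h$ be given by Lemma \ref{lem:reduction} with $\delta=\gamma$, for $U_h$ and $\hat D_h=D_h\cup Z_h$.

\medskip\noindent\textbf{Step 1: normalization.} Almost every $x\in J_u$ is of one of the following two types.
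\begin{itemize}
\item[-] The point $x$ has density one for a piece $P_j$. We set $b=u^-(x)-u^+(x)\neq0$ and $\bar v_h=v_h-a_h^j-u^+(x)$.
\item[-] The point $x$ belongs to $\partial^*P_i\cap\partial^*P_j$, with $P_j$ on the side $y_N>0$. We set $b=a^{ij}(x)$ and $\bar v_h=(v_h-a_h^j)/\ell_h^{ij}$. The zero set of $a^{ij}$ has dimension at most $N-2$, so we may assume that $b\ne0$.
\end{itemize}
In both cases $\bar v_h$ converges in measure, on $P_j$ and on $P_i\cup P_j$ respectively, to a function whose blow-up at $x$ is $b\one_{\{y_N<0\}}$. If $x\in\partial\O$, then $j=1$ and $u^+(x)=0$, so that $\bar v_h$ is a multiple of $v_h$.

Choose a unit vector $\xi$ with $|\xi-\nu(x)|\le\gamma$ and $b\cdot\xi\ne0$. Let $\tilde Q$ be an open cube of center $x$ and side $\tilde r=(1+C\gamma)r$ which contains $\overline{Q_r(x)}$ and has two faces orthogonal to $\xi$. We rotate and rescale $\bar v_h/(b\cdot\xi)$ to the unit cube, with $\xi$ as the last axis, without rescaling its values. For small $r$, and then for small $h$, the resulting function satisfies \eqref{eq:hypgraph}. Indeed, the third condition follows from the description of the blow-up. For the second one, \eqref{eq:red1} bounds the rescaled energy, in the limit $h\to0$, by a constant independent of $r$ times $r^{2-N}\lambda(\overline{\tilde Q})$, which is $O(r)$ by \eqref{eq:blowup}. For the first one, set
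$$
A_h=\frac{\HH(\tilde Q'\cap\Gamma_h)}{\tilde r^{N-1}},\qquad B_h=\frac{|\tilde Q'\cap\hat D_h^{\rm reg}|}{h\tilde r^{N-1}} .
$$
By \eqref{eq:red3}, \eqref{eq:sparse} and \eqref{eq:blowup}, $A_h+B_h\le1+C\gamma$. By \eqref{eq:red2},
\begin{equation}\label{eq:excess}
\tilde r^{1-N}\HH(\tilde Q\cap J_{v_h})\le(1+\gamma)A_h+\tfrac12B_h\le1+C\gamma-\tfrac12B_h .
\end{equation}

\medskip\noindent\textbf{Step 2: the cut.} Let $G$ and $f$ be given by Lemma \ref{lem:graph}, and let $E\subset\tilde Q$ be the region below the graph of $f$, in the original scale. The left-hand side of \eqref{eq:excess} is at least $|G|\ge1-\sigma$. Hence $B_h\le C\sigma$, and \eqref{eq:red2} gives $\HH(\tilde Q\cap J_{v_h}\sm\Gamma_h)\le C\sigma r^{N-1}$. The graph of $f$ lies in $J_{v_h}$ over $G$, so that
$$
\HH(\tilde Q\cap\partial^*E\sm\Gamma_h)\le C\sigma r^{N-1}.
$$
Let $\varphi$ be the colouring of Lemma \ref{lem:colour} for $E$ and $\Gamma_h$. As $P(\Gamma_h)\subset\hat D_h$, we obtain $|\I(\varphi)\sm D_h|\le C\sigma hr^{N-1}$ for small $h$. Moreover, in $Q_r(x)$ we have $\varphi=1$ for $y_N\le-\e r$ and $\varphi=0$ for $y_N\ge\e r$, since $|f|\le\sigma$ and $|\xi-\nu(x)|\le\gamma$. This concludes the proof if $x\in\O$.

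\medskip\noindent\textbf{Step 3: boundary points.} If $x\in\partial\O$, we may assume that $\partial\O$ is a $1$-Lipschitz graph over $\xi^\perp$ near $\tilde Q$. We reset $\varphi$ to zero at the vertices outside $\O$, which gives an $\e$-cut. Each simplex that enters the interface in this way has a vertex $z\notin\O$ of former colour $1$, within distance $Ch$ of $\partial\O$. This vertex belongs to a regular simplex $T$ with $|T\cap E|>|T|/2$. It is enough to show that these simplices $T$ have total volume at most $C\sigma hr^{N-1}$.

For those contained in $\hat D_h$, this follows from $B_h\le C\sigma$. On the others $v_h=U_h$, so that $\zeta=\bar v_h\cdot\xi/(b\cdot\xi)$ is affine on $T$ and $\zeta(z)=0$. By \eqref{eq:remez}, the inequality $|\zeta-1|\le\sigma$ cannot hold on a quarter of $T$. As it holds on the part of $E$ over $G$, at least a quarter of $T$ lies over the complement of $G$. The points within distance $Ch$ of $\partial\O$ which lie over this complement form a set of volume at most $C\sigma hr^{N-1}$.
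\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:graph}]
Let $\alpha=\gamma_0^{1/4}$, which is as small as we wish.

\medskip\noindent\textbf{Step 1: lines with one jump.} For a.e.\ $y'$, the function $\zeta(y',\cdot)$ is piecewise Lipschitz, has derivative $e(v)e_N\cdot e_N$, and jumps only at points of $J_v$. Let $s(y')=\int|e(v)(y',t)|^2dt$. Outside a set of $y'$ of measure at most $C\alpha^2$, we have $s(y')\le\alpha^2/4$, and $|\zeta-\one_{\{t<0\}}|\le\gamma_0$ on the vertical line through $y'$ except on a set of length less than $\alpha$. Such a line must meet $J_v$. By the area formula, the number of points of $J_v$ on a line has integral at most $1+\gamma_0$. Hence the set $G_0$ of those lines which meet $J_v$ exactly once satisfies $|q_0\sm G_0|\le C\alpha^2$. For $y'\in G_0$, let $f(y')$ be the height of the intersection. As $\zeta(y',\cdot)$ oscillates by at most $\alpha/2$ on each side of it,
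$$
|f(y')|\le\alpha\qquad\text{and}\qquad|\zeta(y',t)-\one_{\{t<f(y')\}}|\le\alpha .
$$
We set $f=0$ outside $G_0$. The formula
$$
\beta(A)=\HH\big(J_v\cap(A\times\R)\big)-|A\cap G_0|+|A\sm G_0|+\int_As\,dy'
$$
defines a nonnegative measure on $q_0$ of mass at most $C\alpha^2$. Let $G$ be the set of the points of $G_0$ at which $f$ is approximately continuous, and such that $\beta(q)\le\alpha|q|$ for all open cubes $q\subset q_0$, parallel to the axes, which contain them. By the maximal inequality, $|q_0\sm G|\le C\alpha$.

\medskip\noindent\textbf{Step 2: flatness at each scale.} We claim that, for $\alpha$ small enough, if $q\subset q_0$ is a cube of side $\rho$ with $\beta(q)\le\alpha|q|$, then there is $c_q\in\R$ with
\begin{equation}\label{eq:flatness}
\big|q\cap\{|f-c_q|>\rho\}\big|\le2^{-N-1}|q| .
\end{equation}
Otherwise there are counterexamples with $\alpha_n\to0$. Their sides satisfy $\rho_n<\alpha_n$, since $c_q=0$ works if $\rho\ge\alpha$. We translate vertically by a median of $f$ on $q$ and rescale $q$ to $q_0$. This gives functions $v_n$ and $f_n$, where $f_n$ has median zero and does not converge to zero in measure. The functions $v_n$ are defined on cylinders which exhaust $q_0\times\R$, and
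$$
\HH(J_{v_n})\le1+\alpha_n,\qquad\int|e(v_n)|^2dx\le\alpha_n\rho_n,\qquad v_n\cdot e_N-\one_{\{t<f_n\}}\to0\ \text{ locally in measure.}
$$
Fix $l>0$ and apply Theorem \ref{thm:CC} to $v_n/\sqrt{\alpha_n}$ in $O_l=q_0\times(-l,l)$. We find a Caccioppoli partition $(P_j)$ whose interfaces have total measure at most $1$, and rigid motions $b_n^j$ with $v_n-b_n^j\to0$ a.e.\ in $P_j$. By \eqref{eq:remez} the affine functions $b_n^j\cdot e_N$ are bounded on $O_l$. Along a subsequence they converge to affine functions which take only the values $0$ and $1$ a.e.\ in $P_j$, and are therefore constant. So $\{t<f_n\}$ converges in $L^1(O_l)$ to a union of pieces, whose perimeter in $O_l$ is at most $1$.

By a diagonal argument, $\{t<f_n\}$ converges locally to a set $E$ of perimeter at most $1$ in $q_0\times\R$. It has the form $\{t<f_\infty\}$, where $f_\infty:q_0\to[-\infty,\infty]$ has median zero. The variation of $\one_E$ in the horizontal directions is
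$$
p_{\rm hor}=\int_\R\operatorname{Per}(\{f_\infty>t\};q_0)\,dt\le1 .
$$
If $f_\infty=+\infty$ on a set of positive measure, then for $t>0$ the sets $\{f_\infty>t\}$ have measure between a positive constant and $1/2$. The relative isoperimetric inequality then gives $p_{\rm hor}=\infty$. The value $-\infty$ is excluded in the same way. Thus $f_\infty$ is finite a.e., and the variation of $\one_E$ in the vertical direction equals $1$. The perimeter of $E$ is at least $(1+p_{\rm hor}^2)^{1/2}$, so $p_{\rm hor}=0$ and $f_\infty=0$. Hence $f_n\to0$ in measure along the subsequence. This contradicts the failure of \eqref{eq:flatness}.

\medskip\noindent\textbf{Step 3: conclusion.} Let $y'\in G$ belong to a cube $q\subset q_0$ of side $\rho$. Take nested cubes $q=q^0\supset q^1\supset\dots$ which contain $y'$ and have sides $2^{-i}\rho$. The exceptional sets in \eqref{eq:flatness} for $q^i$ and $q^{i+1}$ do not cover $q^{i+1}$, so $|c_{q^i}-c_{q^{i+1}}|\le2^{1-i}\rho$. By approximate continuity, $c_{q^i}\to f(y')$. Therefore $|f(y')-c_q|\le4\rho$. Any two points of $G$ lie in a cube $q\subset q_0$ whose side is at most twice their distance. Thus $f$ is $16$-Lipschitz on $G$, and it suffices to extend $f|_G$ to $q_0$ and truncate it at $\pm\sigma$.
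\end{proof}

\section{The quasi-static evolution}\label{sec:evolution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We set
$$
\ee_h(t)=e\big(w_h(t^h)+U_h(t)\big)\one_{\O_h\sm D_h(t)},\qquad c_h(t)=\frac{|D_h(t)\sm\Sigma_h|}h .
$$
The terms $o(1)$ below refer to $h\to0$.

\medskip\noindent\textbf{Step 1: a priori estimates.} By \eqref{eq:scheme}, for every $t$,
\begin{equation}\label{eq:dstab}
\tfrac12\|\ee_h(t)\|^2\le\W_h(t^h,U,D)+\frac{|D\sm D_h(t)|}h\qquad\text{for all }(U,D)\in X_h\text{ with }D\supset D_h(t).
\end{equation}
Taking $(U,D)=(0,D_h(t))$ shows that $\|\ee_h(t)\|\le C$. Testing \eqref{eq:scheme} with $(U^{i-1},D^{i-1})$ and summing over $i$ gives, uniformly for $s\le t$,
\begin{equation}\label{eq:upper}
\tfrac12\|\ee_h(t)\|^2+c_h(t)\le\tfrac12\|\ee_h(s)\|^2+c_h(s)+\int_s^t\langle\ee_h(r),\dot g(r)\rangle\,dr+o(1).
\end{equation}
Since the initial energy is at most $\E_h(0,0,\Sigma_h)\le C$, we get $c_h\le C$. So $(U_h(t),D_h(t))$ is bounded. As in \eqref{eq:Wh}, uniformly in $s$ and $t$,
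\begin{equation}\label{eq:shift}
\W_h(s^h,U_h(t),D_h(t))=\tfrac12\|\ee_h(t)+g(s)-g(t)\|^2+o(1).
\end{equation}

Let $s\le t$. On $\O_h\sm D_h(t)$, the difference $\ee_h(s)-\ee_h(t)$ equals $e(U_h(s)-U_h(t))+e(w_h(s^h)-w_h(t^h))$. The Euler-Lagrange equation for $U_h(t)$ thus gives $|\langle\ee_h(t),\ee_h(s)-\ee_h(t)\rangle|\le C(t-s)+o(1)$. On the other hand, \eqref{eq:dstab} at time $s$ and \eqref{eq:shift} give
$$
\tfrac12\|\ee_h(s)\|^2\le\tfrac12\|\ee_h(t)\|^2+c_h(t)-c_h(s)+C(t-s)+o(1).
$$
Combining the two, we find, uniformly for $s\le t$,
\begin{equation}\label{eq:cont}
\|\ee_h(s)-\ee_h(t)\|^2\le C\big(c_h(t)-c_h(s)+t-s\big)+o(1).
\end{equation}

\medskip\noindent\textbf{Step 2: definition of the crack.} By Helly's theorem we may assume that $c_h(t)\to c(t)$ for all $t$, with $c$ nondecreasing. Let $I\subset[0,1]$ be a countable dense set which contains $0$, $1$ and the discontinuity points of $c$. By Proposition \ref{prop:lower} and a diagonal argument, we may assume that for every $t\in I$ the sequence $(U_h(t),D_h(t))$ converges to some $u(t)\in X$, and that $h^{-1}\one_{D_h(t)\sm\Sigma_h}dx\wto\mu_t$. The measures $\mu_t$ increase with $t$ and have mass $c(t)$. For $t\in[0,1]$ we define
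$$
K(t)=\bigcup_{s\in I,\ s\le t}J_{u(s)}\sm\Sigma .
$$
Irreversibility is then clear. Since $\Sigma$ is closed, Proposition \ref{prop:lower} shows that, for $t\in I$,
\begin{equation}\label{eq:mut}
\mu_t\ge\HH\res K(t)\qquad\text{and}\qquad\ee_h(t)\wto\ee(t):=e(u(t))+g(t).
\end{equation}
In particular $K:=K(1)$ is rectifiable. For $t\in I$, let $\theta_t$ be the density of $\mu_t$ on $K$. Outside a negligible subset of $K$, it is nondecreasing in $t$, and $\theta_t\ge1$ on $K(t)$.

We shall use the quantity
$$
\omega(s,t)=(t-s)\big(c(t)-c(s)+t-s\big)^{1/2}.
$$
By the Cauchy-Schwarz inequality, every partition $(t_i)$ of a subinterval of $[0,1]$ satisfies
\begin{equation}\label{eq:sumomega}
\sum_i\omega(t_{i-1},t_i)\le C\max_i(t_i-t_{i-1})^{1/2}.
\end{equation}

\medskip\noindent\textbf{Step 3: cracks are created at the exact cost.} We show that, for every $t\in I$ and almost every $x\in K(t)$,
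\begin{equation}\label{eq:noexcess}
\vartheta_t(x):=\inf\big\{\theta_s(x):\ s\in I,\ s\le t,\ x\in J_{u(s)}\big\}=1 .
\end{equation}
Let $s<t$ in $I$. We apply Proposition \ref{prop:surgery} to $(U_h(t),D_h(t))$, with $F_h=D_h(s)$, with $S=K\sm K(s)$, and with no separation assumption. Here $\mu'=\mu_t-\mu_s$ and $S\cap J_{u(t)}\subset K(t)\sm K(s)$. We use $(\tilde U_h,\tilde D_h\cup D_h(s))$ in \eqref{eq:dstab} at time $s$. By \eqref{eq:shift},
\begin{multline*}
\tfrac12\|\ee_h(s)\|^2\le\tfrac12\|\ee_h(t)+g(s)-g(t)\|^2+c(t)-c(s)\\
-\int_{K\sm K(s)}(\theta_t-\theta_s)\,d\HH+\HH(K(t)\sm K(s))+2\eta+o(1).
\end{multline*}
We add \eqref{eq:upper}, use \eqref{eq:cont}, and let $h\to0$ and then $\eta\to0$. This yields
\begin{multline}\label{eq:key}
\int_{K\sm K(s)}(\theta_t-\theta_s)\,d\HH-\HH(K(t)\sm K(s))\\
\le\limsup_h\int_s^t\langle\ee_h(r)-\ee_h(t),\dot g(r)\rangle\,dr+C(t-s)^2\le C\omega(s,t).
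\end{multline}
At the initial time we apply Proposition \ref{prop:surgery} to $(U_h(0),D_h(0))$ with $F_h=\Sigma_h$ and $S=K$. The minimality of $(U_h(0),D_h(0))$ gives
\begin{equation}\label{eq:key0}
\int_K\theta_0\,d\HH\le\HH(K(0)).
\end{equation}

Let $0=t_0<\dots<t_n=1$ be points of $I$. Set $A_0=K(0)$ and $A_i=K(t_i)\sm K(t_{i-1})$. We add \eqref{eq:key0} and the inequalities \eqref{eq:key} for the pairs $(t_{i-1},t_i)$. A point of $A_j$ belongs to $K\sm K(t_{i-1})$ exactly when $i\le j$. At such a point the integrands therefore add up to $\theta_{t_j}$, and we obtain
$$
\sum_{j=0}^n\int_{A_j}(\theta_{t_j}-1)\,d\HH\le C\sum_{i=1}^n\omega(t_{i-1},t_i).
$$
Fix $t\in I$ and consider partitions containing $t$. If $t_j\le t$, then $1\le\vartheta_t\le\theta_{t_j}$ on $A_j$. Hence $\int_{K(t)}(\vartheta_t-1)\,d\HH$ is bounded by the right-hand side, which tends to zero with the step of the partition by \eqref{eq:sumomega}. This proves \eqref{eq:noexcess}.

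\medskip\noindent\textbf{Step 4: stability at the times of $I$.} Let $t\in I$ and $\e>0$, and let $\gamma$ be given by Proposition \ref{prop:separation}. By \eqref{eq:noexcess}, for almost every $x\in K(t)$ there is $s\le t$ in $I$ such that $x\in J_{u(s)}$ and $\theta_s(x)<1+\gamma$. As $x\notin\Sigma$, the set $\Sigma_h$ does not contribute to the density at $x$. We apply Proposition \ref{prop:separation} at time $s$ and recall that $D_h(s)\subset D_h(t)$. It follows that $D_h(t)$ separates along $K(t)$. It also separates along $\Sigma$, because it contains $\Sigma_h$.

Let $v\in X$. We apply Proposition \ref{prop:recovery} with $F_h=D_h(t)$, along a subsequence realizing the upper limit of $\|\ee_h(t)\|$, and insert the result in \eqref{eq:dstab}. We get
\begin{equation}\label{eq:stabI}
\W(t,u(t))\le\limsup_h\tfrac12\|\ee_h(t)\|^2\le\W(t,v)+\HH\big(J_v\sm(K(t)\cup\Sigma)\big),
\end{equation}
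where the first inequality comes from \eqref{eq:mut}. This is the stability condition. The choice $v=u(t)$ shows that $\ee_h(t)\to\ee(t)$ strongly.

In the same way, Proposition \ref{prop:recovery} with $F_h=\Sigma_h$ gives $\W(0,u(0))+c(0)\le\W(0,v)+\HH(J_v\sm\Sigma)$ for all $v\in X$. Taking $v=u(0)$ and using \eqref{eq:mut}, we find $c(0)=\HH(K(0))$. Initial minimality follows.

\medskip\noindent\textbf{Step 5: energy balance.} At a time $t\notin I$ the function $c$ is continuous. By \eqref{eq:cont} and Step 4, $\ee_h(t)$ is then a Cauchy sequence in $L^2$. Thus $\ee_h(t)\to\ee(t)$ strongly for every $t\in[0,1]$, and
\begin{equation}\label{eq:contlim}
\|\ee(s)-\ee(t)\|^2\le C\big(c(t)-c(s)+t-s\big)\qquad\text{for }s\le t.
\end{equation}
Passing to the limit in \eqref{eq:upper} by dominated convergence, we obtain
\begin{equation}\label{eq:upperlim}
\tfrac12\|\ee(t)\|^2+c(t)\le\E(0)+\int_0^t\langle\ee(r),\dot g(r)\rangle\,dr .
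\end{equation}
Conversely, let $t\in I$ and let $(t_i)\subset I$ be a partition of $[0,t]$. We use \eqref{eq:stabI} at time $t_{i-1}$ with $v=u(t_i)$. Together with \eqref{eq:contlim}, this gives
$$
\E(t_i)-\E(t_{i-1})\ge\langle\ee(t_i),g(t_i)-g(t_{i-1})\rangle-C(t_i-t_{i-1})^2\ge\int_{t_{i-1}}^{t_i}\langle\ee(r),\dot g(r)\rangle\,dr-C\omega(t_{i-1},t_i).
$$
We sum over $i$ and refine the partition. By \eqref{eq:sumomega},
$$
\tfrac12\|\ee(t)\|^2+\HH(K(t))\ge\E(0)+\int_0^t\langle\ee(r),\dot g(r)\rangle\,dr .
$$
Comparing with \eqref{eq:upperlim} and \eqref{eq:mut}, we conclude that $c(t)=\HH(K(t))$, that $\mu_t=\HH\res K(t)$, and that the energy balance holds, for every $t\in I$.

\medskip\noindent\textbf{Step 6: the remaining times.} Let $t\notin I$. Since $c$ is continuous at $t$, we have $\HH(K(t))=c(t)$. Any weak* limit of $h^{-1}\one_{D_h(t)\sm\Sigma_h}dx$ has mass $c(t)$ and dominates $\HH\res K(s)$ for all $s<t$ in $I$. It is therefore equal to $\HH\res K(t)$. Let $u(t)$ be the limit of a convergent subsequence of $(U_h(t),D_h(t))$. By Proposition \ref{prop:lower}, $\ee(t)=e(u(t))+g(t)$ and $J_{u(t)}\subset K(t)\cup\Sigma$. Finally, $\ee(s)\to\ee(t)$ as $s\nearrow t$, by \eqref{eq:contlim}. Letting $s\nearrow t$ along $I$ in the stability condition and in the energy balance, we obtain both of them at time $t$.
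\end{proof}

\end{document}
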